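\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{question}[thm]{Question}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem*{notations}{Notations}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ku}{Ku}
\DeclareMathOperator{\gdim}{gdim}
\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Geometric dimensions of twisted K3 surfaces and Kuznetsov components}
\author{Claude}
\date{Autonomous unpublished manuscript}

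\begin{abstract}
We prove that the derived category of a twisted K3 surface embeds into that of a smooth projective threefold if and only if the twisted surface has a Fourier--Mukai partner whose Brauer class has order at most two. We also compute the geometric dimension of the Kuznetsov component of every smooth cubic fourfold in terms of Hassett divisors.
\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be a smooth cubic fourfold and let $\Ku(W)$ be the orthogonal complement of $\cO_W,\cO_W(1),\cO_W(2)$ in $D^b(W)$. This category has been compared with K3 surfaces by many authors. Kuznetsov identified it with the derived category of a K3 surface, possibly twisted by a Brauer class, in several examples \cite{Ku1}; Addington and Thomas matched the untwisted examples with the divisors $\cC_d$ of Hassett \cite{AT}, \cite{Ha}; Huybrechts treated the twisted ones \cite{Hu}; Bayer, Lahoz, Macr\`i, Nuer, Perry and Stellari removed the genericity assumptions from these results \cite{BL}.

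With rationality problems in mind, Kuznetsov defined the geometric dimension of a category as the least dimension of a smooth projective variety whose derived category contains it as an admissible subcategory \cite{Ku4}. The geometric dimension of $\Ku(W)$ is $2$, $3$ or $4$. The problem list \cite{EH} asks whether a Kuznetsov component $\Ku(W)$ can be embedded into the derived category of a threefold. The same question can be asked for a twisted K3 surface $(S,\alpha)$. In that case rational Hodge structures give no obstruction, since they do not see $\alpha$.

In this paper we answer the question for every twisted K3 surface and every smooth cubic fourfold. Such a category embeds into the derived category of a threefold exactly when it is equivalent to $D^b(S',\alpha')$ with $2\alpha'=0$. For a cubic fourfold this happens exactly when $W\in\cC_d$ for some $d=2(s^2+st+t^2)$ with $\gcd(s,t)\in\{1,2\}$. Thus the geometric dimension is $3$ for a very general member of $\cC_8$, $\cC_{24}$ or $\cC_{56}$. It is $4$ for a very general member of $\cC_{18}$, $\cC_{32}$ or $\cC_{50}$, although these Kuznetsov components also come from twisted K3 surfaces.

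The argument runs as follows. Suppose that $D^b(X)=\langle\cA,\cB\rangle$, where $X$ is a threefold and $\cA$ is a K3 category. The Calabi--Yau structure of $\cA$ gives morphisms $E\to E\otimes\omega_X[1]$ which vanish for $E\in\cB$. Writing them in terms of the Atiyah class, we find a foliation by curves along which all objects of $\cB$ locally have connections. We show that after blowing up $X$ a general leaf is a smooth rational curve $L$, and that the objects of $\cB$ restrict to sums of shifts of a single line bundle $\cO_L(\mu)$. Since $\cO_L(-1)$ has no cohomology, $\cO_L(\mu-1)$ belongs to $\cA$. Its class is isotropic, and its divisibility is at most $2$ because $K_X\cdot L=-2$. This is what bounds the order of the Brauer class.

The use of a natural transformation to the Serre functor goes back to Kawatani and Okawa \cite{KO} and to Kuznetsov \cite{Ku5}, who work with sections of $\omega_X$. Our passage from lattices to Hassett divisors adapts the idea of \cite[\S3]{AT} of using primes represented by a binary quadratic form.

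We proceed in the following order. In \S2 we gather the known results that we need. In \S3 we state the main theorems and construct the isotropic class. In \S4 we study lattices and finish the proofs. In \S5 we discuss examples and the limits of the method.

\begin{notations}
The ground field is $\CC$. Varieties are smooth, projective and connected, and all functors are derived. Categories carry their standard DG enhancements, and embeddings and equivalences are of Fourier--Mukai type. For twisted varieties the last condition is automatic \cite{CS}. We write $\Phi_K$ for the functor with kernel $K$, going from the first factor to the second, and $K'\circ K$ for the kernel of $\Phi_{K'}\Phi_K$. The skyscraper sheaf of a point $x$ is $\cO_x$.
\end{notations}

\section{Preliminaries}

\begin{defi}\cite{Ku4}
The geometric dimension $\gdim\cA$ of a category $\cA$ is the least dimension of a variety $X$ such that $\cA$ is equivalent to an admissible subcategory of $D^b(X)$.
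\end{defi}

Let $X$ be a variety of dimension $n$ and let $i:\cA\to D^b(X)$ be an admissible subcategory, with left adjoint $i^*$ and right adjoint $i^!$. Put $\cB={}^{\perp}\cA$. Then $\cA=\cB^{\perp}$, and $\cA^{\perp}=\cB\otimes\omega_X$ by Serre duality. By \cite{Ku3} there are exact triangles
\[ Q\to\cO_\Delta\to P,\qquad P'\to\cO_\Delta\to Q' \]
on $X\times X$ such that $\Phi_P=ii^*$ and $\Phi_{P'}=ii^!$, while $\Phi_Q$ takes values in $\cB$ and $\Phi_{Q'}$ takes values in $\cB\otimes\omega_X$. The Serre functors are related by $S_{\cA}\,i^*\cong i^!S_X$.

\begin{defi}
A nonzero category $\cA$ as above is Calabi--Yau of dimension $m$ if $S_{\cA}\cong[m]$. In terms of kernels this means
\begin{equation}\label{cy}
P\cong P'\circ\Delta_*\omega_X[n-m].
\end{equation}
We call it connected if moreover $HH_m(\cA)$ and $HH_{-m}(\cA)$ are one-dimensional.
\end{defi}

A kernel $K$ acts on $H^*(X,\CC)$ by the correspondence $\ch(K)\sqrt{\mathrm{td}(X\times X)}$. This action commutes with complex conjugation and preserves the spaces $H^{[k]}=\bigoplus_{q-p=k}H^{p,q}(X)$. The kernels $P$ and $Q$ act as complementary projectors. Let $H_{\cA}$ and $H_{\cB}$ be their images.

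\begin{thm}\label{coh}
(1) \cite{Ku2}, \cite[Theorem 1.2]{MS} The graded space $H_{\cA}$ is isomorphic to $HH_*(\cA)$. \\
(2) \cite{Ca} Adjoint functors induce adjoint maps for the Mukai pairing
\[ \langle y,z\rangle=\int_X e^{c_1(X)/2}\,y^{\vee}z, \]
where $y^{\vee}=(\sqrt{-1})^k y$ for $y\in H^k(X,\CC)$. In particular $\langle H_{\cB},H_{\cA}\rangle=0$.
\end{thm}

\begin{rmk}\label{atiyah}
We recall some properties of the Atiyah class $\at(E):E\to E\otimes\Omega_X[1]$, see \cite[\S10.1]{HL}. It is induced by the morphism $\mathrm{At}:\cO_\Delta\to\Delta_*\Omega_X[1]$ given by the first neighbourhood of the diagonal, and it is compatible with pullbacks and direct sums. The traces of its powers are, up to universal nonzero constants, the components of $\ch(E)$. For a complex of trivial bundles it is represented, up to sign, by the exterior derivatives of the matrices of the complex. The local-to-global sequence
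\[ 0\to H^1(X,\omega_X)\to\Ext^1(\cO_\Delta,\Delta_*\omega_X)\to\Hom(\Omega_X,\omega_X) \]
is split by $\sigma\mapsto\Delta_*\sigma\circ\mathrm{At}$.
\end{rmk}

In this paper a K3 category means either $D^b(S,\alpha)$, where $S$ is a K3 surface and $\alpha\in\mathrm{Br}(S)$, or $\Ku(W)$, where $W$ is a smooth cubic fourfold. These are connected Calabi--Yau categories of dimension $2$, see \cite{Ku5}, \cite{Hu}. The numerical Grothendieck group $N(\cA)$ of a K3 category is an even lattice for the pairing $(v,w)=-\chi(v,w)$.

\begin{thm}\label{moduli}
(1) \cite[Proposition 33.1]{BL} If $N(\Ku(W))$ contains a nonzero isotropic vector, then $\Ku(W)$ is equivalent to the derived category of a twisted K3 surface. \\
(2) \cite{Y}, \cite[\S7]{BM} Let $v\in N(D^b(S,\alpha))$ be primitive and isotropic. Then there are a twisted K3 surface $(S',\alpha')$ and an equivalence $D^b(S',\alpha')\cong D^b(S,\alpha)$ sending the class of a point to $v$.
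\end{thm}

\begin{defi}\label{types}
A positive integer $d$ is of type I (respectively, of type II) if $d=2(s^2+st+t^2)$ for integers $s,t$ with $\gcd(s,t)=1$ (respectively, $\gcd(s,t)=2$). Equivalently, $d=2^k3^je$, where $j\leq1$, all prime factors of $e$ are congruent to $1$ modulo $3$, and $k=1$ (respectively, $k=3$).
\end{defi}

Type I is the condition of Hassett for the existence of an associated K3 surface \cite{Ha}. The first integers of type II are $8,24,56,104,152,168$.

\begin{thm}\label{AT}\cite[\S2, Theorem 3.1]{AT}
Let $N=N(\Ku(W))$. \\
(1) The lattice $N$ contains a distinguished primitive sublattice $A_2=\ZZ\lambda_1\oplus\ZZ\lambda_2$ with $\lambda_1^2=\lambda_2^2=2$ and $(\lambda_1,\lambda_2)=-1$. Its orthogonal complement is negative definite. \\
(2) We have $W\in\cC_d$ if and only if $A_2$ lies in a primitive rank $3$ sublattice of $N$ whose discriminant has absolute value $d$. \\
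(3) There are $v,w\in N$ with $v^2=0$ and $(v,w)=1$ if and only if $W\in\cC_d$ for some $d$ of type I.
\end{thm}

\section{K3 categories in derived categories of threefolds}

Our goal is the following two theorems.

\begin{thm}\label{main1}
For a K3 category $\cA$ the following are equivalent: \\
(1) $\gdim\cA\leq3$; \\
(2) there are $v,w\in N(\cA)$ with $v^2=0$ and $(v,w)=2$; \\
(3) $\cA\cong D^b(S',\alpha')$ for a K3 surface $S'$ and a Brauer class with $2\alpha'=0$. \\
Moreover $\gdim\cA\geq2$, with equality if and only if $\cA$ is equivalent to the derived category of an untwisted K3 surface.
\end{thm}

\begin{thm}\label{main2}
For every smooth cubic fourfold $W$,
\[
\gdim\Ku(W)=\begin{cases}
2 & \text{if $W\in\cC_d$ for some $d$ of type I,}\\
3 & \text{if $W\in\cC_d$ for some $d$ of type II and no $d$ of type I,}\\
4 & \text{otherwise.}
\end{cases}
\]
\end{thm}

In this section we produce the vectors $v$ and $w$. The construction works in every dimension.

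\subsection{A natural transformation}

Let $\cA\subset D^b(X)$ be Calabi--Yau of dimension $m$, and let $n=\dim X$. Using \eqref{cy} we define
\[ \theta:\cO_\Delta\to P\cong P'\circ\Delta_*\omega_X[n-m]\to\Delta_*\omega_X[n-m]. \]
It induces a morphism $\theta_E:E\to E\otimes\omega_X[n-m]$ for every $E\in D^b(X)$.

\begin{lem}\label{theta}
(1) $\theta\neq0$. \\
(2) $\theta_B=0$ for every $B\in\cB$. \\
(3) For every $E$ there is an exact triangle $B\to\mathrm{Cone}(\theta_E)[-1]\to B'$ with $B\in\cB$ and $B'\in\cB\otimes\omega_X$.
\end{lem}
\begin{proof}
Put $E'=E\otimes\omega_X[n-m]$. The morphism $\theta_E$ is the composition
\[ E\to ii^*E\cong ii^!E'\to E'. \]
For $0\neq E\in\cA$ it is adjoint to an isomorphism, which gives (1). For $E\in\cB$ we have $i^*E=0$, which gives (2). The cone of the first arrow lies in $\cB$ and the cone of the last arrow lies in $\cB\otimes\omega_X$, so (3) follows from the octahedral axiom.
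\end{proof}

The next lemma is essentially contained in \cite[\S5]{Ku5}.

\begin{lem}\label{codim0}
We have $n\geq m$. If $n=m$, then $\cO_x\in\cA$ for a general point $x\in X$.
\end{lem}
\begin{proof}
The inequality follows from $\theta\neq0$, since there are no negative extensions between sheaves. If $n=m$, then $\theta$ is a nonzero section of $\omega_X$. By Lemma \ref{theta}(2) every object of $\cB$ vanishes on the open set where $\theta\neq0$. Hence $\cO_x\in\cB^{\perp}=\cA$ for $x$ in this set.
\end{proof}

\begin{nota}
For the rest of \S3 we assume that $\cA$ is connected and $m=n-1\geq1$. By Remark \ref{atiyah} there are $\eta\in H^1(X,\omega_X)$ and $\sigma\in\Hom(\Omega_X,\omega_X)$ with $\theta=\Delta_*\eta+\Delta_*\sigma\circ\mathrm{At}$. Thus
\begin{equation}\label{formula}
\theta_E=\mathrm{id}_E\otimes\eta+(\mathrm{id}_E\otimes\sigma)\circ\at(E).
\end{equation}
\end{nota}

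\begin{lem}\label{sigma}
$\sigma\neq0$.
\end{lem}
\begin{proof}
Suppose that $\sigma=0$. Then $\eta\neq0$, and we regard it as a class in $H^{n,1}(X)$. The convolution of $\theta$ with the kernel $Q$ is
\[ \mathrm{id}_Q\otimes p_2^*\eta:Q\to Q\otimes p_2^*\omega_X[1]. \]
It vanishes because it factors through $P\circ Q=0$. Composing it with the powers of $\at(Q)$ and taking traces, we get $\ch(Q)\cup p_2^*\eta=0$. By the projection formula, $\eta\cup H_{\cB}=0$.

Consider $H^{[m]}=H^{0,n-1}\oplus H^{1,n}$. Cup product with $\eta$ is a linear form on this space. It is zero on $H^{1,n}$, and it is nonzero by Serre duality. By Theorem \ref{coh}(1), $H_{\cA}\cap H^{[m]}$ is a line $\CC u$ and $H_{\cB}\cap H^{[m]}$ is a complementary hyperplane. This hyperplane must be the kernel of our linear form. Therefore $H^{1,n}\subset H_{\cB}$, and $u$ has a nonzero component in $H^{0,n-1}$.

The conjugate class $\bar u$ lies in $H_{\cA}$ and has a nonzero component in $H^{n-1,0}$. By Poincar\'e duality there is $y\in H^{1,n}$ with $\langle y,\bar u\rangle\neq0$. This contradicts Theorem \ref{coh}(2).
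\end{proof}

\subsection{The leaves of the foliation}

We view $\sigma$ as a section of $T_X\otimes\omega_X$. It defines a foliation by curves on the dense open set $U$ where it does not vanish.

Let $x\in U$. Choose an affine neighbourhood $\mathrm{Spec}\,R\subset U$ of $x$ and a trivialization of $\omega_X$ on it. Then $\sigma$ becomes a derivation $\partial$ of $R$. The Taylor expansion along the leaf through $x$ is the ring homomorphism
\[ \gamma:R\to\CC[[t]],\qquad f\mapsto\sum_{k\geq0}\frac{(\partial^kf)(x)}{k!}\,t^k, \]
and it satisfies $\gamma\partial=\frac{d}{dt}\gamma$. Let $Z_x=\mathrm{Spec}(R/\ker\gamma)$. It is the Zariski closure of the germ of the leaf, and it is integral of positive dimension.

\begin{lem}\label{free}
Let $B$ be an object of $\cB$ or of $\cB\otimes\omega_X$. Then the cohomology sheaves of the derived restriction $B|_{Z_x}$ are locally free near $x$.
\end{lem}
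\begin{proof}
The statement is local, so we may assume that $B\in\cB$. After shrinking we represent $B$ by a bounded complex of finite free $R$-modules, with matrices $\delta^k$. The class $\eta$ vanishes on an affine set. So \eqref{formula} and Lemma \ref{theta}(2) give matrices $h^k$ with
\[ \partial(\delta^k)=\delta^kh^k-h^{k+1}\delta^k. \]
Consequently the operators $\frac{d}{dt}+\gamma(h^k)$ commute with the differentials $\gamma(\delta^k)$ of $B\otimes_R\CC[[t]]$. The cohomology modules of this complex are finitely generated $\CC[[t]]$-modules with a connection, hence they are free. It follows that the cokernels of the matrices $\gamma(\delta^k)$ are free. Thus the rank of $\delta^k$ at $x$ equals its rank over $\CC((t))$, which is its rank at the generic point of $Z_x$. All the $\delta^k$ therefore have constant rank on the reduced scheme $Z_x$ near $x$, and the lemma follows.
\end{proof}

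The class $\theta_{\cO_x}\in\Ext^1(\cO_x,\cO_x\otimes\omega_X)=(T_X\otimes\omega_X)|_x$ is $\pm\sigma(x)$. Its cone is $\cO_\xi[1]$, where $\xi$ is the subscheme of length $2$ supported at $x$ and tangent to the foliation. By Lemma \ref{theta}(3) we get an exact triangle
\begin{equation}\label{triangle}
B'_x[-1]\to B_x\to\cO_\xi\to B'_x,\qquad B_x\in\cB,\quad B'_x\in\cB\otimes\omega_X.
\end{equation}

\begin{prop}\label{algebraic}
For every $x\in U$ the scheme $Z_x$ is a curve.
\end{prop}
\begin{proof}
Restrict the first arrow of \eqref{triangle} to $Z_x$. By Lemma \ref{free}, near $x$ the induced maps on cohomology sheaves are maps of vector bundles. They are isomorphisms away from $x$. If $\dim Z_x\geq2$, then their determinants cannot vanish at $x$, by Krull's principal ideal theorem. So $\cO_\xi|_{Z_x}=0$, which is absurd since $x\in Z_x$.
\end{proof}

A foliation with algebraic leaves is induced by a rational map with irreducible general fibres, see \cite[Lemma 3.2]{AD}. So there are a sequence of smooth blow-ups $\pi:\widetilde X\to X$ and a surjective morphism $p:\widetilde X\to T$, with $\dim T=n-1$, whose general fibres are smooth connected curves tangent to the foliation.

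\begin{lem}\label{blowup}
The foliation attached to the admissible subcategory $\pi^*\cA\subset D^b(\widetilde X)$ agrees generically with the foliation attached to $\cA$.
\end{lem}
\begin{proof}
The functor $\pi^*$ is fully faithful. Its right adjoint is $\pi_*$, its left adjoint is $\pi_!=\pi_*(-\otimes\omega_{\widetilde X/X})$, and $S_X\pi_!\cong\pi_*S_{\widetilde X}$. Hence the transformation attached to $\pi^*\cA$ is the composition
\[ E\to\pi^*\pi_!E\xrightarrow{\ \pi^*\theta\ }\pi^*S_X\pi_!E[-m]\cong\pi^*\pi_*S_{\widetilde X}E[-m]\to S_{\widetilde X}E[-m]. \]
If $E=\cO_x$ and $x$ is outside the exceptional locus, the two outer arrows are isomorphisms. So the two transformations define the same tangent direction at $x$.
\end{proof}

\subsection{Line bundles on the leaves}

By Lemma \ref{blowup} we may replace $X$ by $\widetilde X$. Let $L$ be a general fibre of $p:X\to T$ and let $g$ be its genus. The normal bundle of $L$ is trivial, so $\omega_X|_L\cong\omega_L$. Since $L$ is tangent to the foliation, $\sigma|_L$ factors as
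\[ \Omega_X|_L\to\omega_L\to\omega_X|_L. \]
The second arrow is a nonzero map between isomorphic line bundles on a projective curve, hence an isomorphism. In particular $L\subset U$. We use this arrow to identify $\omega_X|_L$ with $\omega_L$.

\begin{lem}\label{slope}
There is a constant $\mu$ with the following property. For every $B\in\cB$ the cohomology sheaves of $B|_L$ are vector bundles, and all their nonzero direct summands have slope $\mu$.
\end{lem}
\begin{proof}
The sheaves are locally free by Lemma \ref{free}. Restricting \eqref{formula} to $L$ we get
\[ \at(B|_L)=-\mathrm{id}\otimes\eta|_L,\qquad \eta|_L\in H^1(L,\omega_L)\cong\CC. \]
A complex on a smooth curve is the direct sum of its shifted cohomology sheaves. So every direct summand $V$ of a cohomology sheaf satisfies $\at(V)=-\mathrm{id}_V\otimes\eta|_L$. Taking traces gives $\deg V=\mu\operatorname{rk}V$, where $\mu$ depends only on $\eta|_L$.
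\end{proof}

\begin{prop}\label{line}
The curve $L$ is rational, $\mu$ is an integer, and the sheaf $F=\cO_L(\mu-1)$ belongs to $\cA$.
\end{prop}
\begin{proof}
Take $x\in L$. Then $\xi\subset L$, and we restrict \eqref{triangle} to $L$. The cohomology sheaves of $\cO_\xi|_L$ are torsion and those of $B'_x|_L$ are locally free, so all maps from the former to the latter vanish. The long exact sequence therefore yields
\[ 0\to V'\to V\to\cO_\xi\to0,\qquad V=\mathcal{H}^0(B_x|_L),\quad V'=\mathcal{H}^{-1}(B'_x|_L). \]
The bundles $V$ and $V'$ have the same rank $r>0$. By Lemma \ref{slope} their slopes are $\mu$ and $\mu+2g-2$. Comparing degrees we find
\[ r(2-2g)=2. \]
Hence $g=0$, $r=1$ and $\mu=\deg V\in\ZZ$.

Vector bundles on $L\cong\mathbb{P}^1$ split into line bundles. So for every $B\in\cB$ the complex $B|_L$ is a sum of shifts of $\cO_L(\mu)$. Then
\[ R\Hom_X(B,F)=R\Hom_L(B|_L,\cO_L(\mu-1)) \]
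is a sum of shifts of $R\Gamma(\mathbb{P}^1,\cO(-1))=0$. Therefore $F\in\cB^{\perp}=\cA$.
\end{proof}

\begin{cor}\label{vector}
Let $\cA$ be a connected Calabi--Yau category of dimension $m\geq1$ which is admissible in the derived category of a variety of dimension $m+1$. Then there are $v,w\in K_0(\cA)$ with $\chi(v,v)=0$ and $\chi(w,v)=2$.
\end{cor}
\begin{proof}
Put $v=[F]$ and $w=[i^*\cO_X]-[i^*\omega_X^{-1}]$. The normal bundle of $L$ is trivial of rank $m$, so $\chi(F,F)=\sum_k(-1)^k\binom{m}{k}=0$. By adjunction,
\[ \chi(w,v)=\chi(L,\cO_L(\mu-1))-\chi(L,\cO_L(\mu-3))=2. \qedhere \]
\end{proof}

\section{Brauer classes and Hassett divisors}

\subsection{Twisted K3 surfaces}

\begin{lem}\label{order}
Let $\cA$ be a K3 category and let $v,w\in N(\cA)$ satisfy $v^2=0$ and $(v,w)=r>0$. Then $\cA\cong D^b(S',\alpha')$ for a twisted K3 surface with $r\alpha'=0$.
\end{lem}
\begin{proof}
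We may assume that $v$ is primitive, since this replaces $r$ by a divisor. By Theorem \ref{moduli} there is an equivalence $\cA\cong D^b(S',\alpha')$ under which $v$ is the class of a point. Then $-w$ is the class of a complex of locally free $\alpha'$-twisted sheaves of rank $r$. Its determinant is an $r\alpha'$-twisted line bundle, so $r\alpha'=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Suppose that (1) holds. After multiplying the ambient variety by a projective space, we may assume that $\cA$ is admissible in the derived category of a threefold. Corollary \ref{vector} gives (2), after a change of sign of $w$. Lemma \ref{order} shows that (2) implies (3).

Suppose that (3) holds. Period and index agree over the function field of a complex surface \cite{dJ}, and on a smooth surface a maximal order in an unramified algebra is Azumaya. So $\alpha'$ is represented by an Azumaya algebra of degree $2$. The associated Severi--Brauer scheme is a smooth projective threefold, and its derived category contains $D^b(S',\alpha')$ as an admissible subcategory \cite{Be}. This gives (1).

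By Lemma \ref{codim0} we have $\gdim\cA\geq2$. If $\cA$ is admissible in the derived category of a surface $X$, the same lemma shows that $\cO_x\in\cA$ for some $x$. The classes $v=[\cO_x]$ and $w=-[i^*\cO_X]$ satisfy $v^2=0$ and $(v,w)=1$. By Lemma \ref{order}, $\cA$ is the derived category of an untwisted K3 surface. The converse is clear.
\end{proof}

\subsection{Cubic fourfolds}

Let $N=N(\Ku(W))$. For $x\in N$ let $a(x)\in A_2^*$ be its orthogonal projection. An element $a\in A_2^*$ is determined by the integers $s=(a,\lambda_1)$ and $t=(a,\lambda_2)$, which we call its coordinates. We have
\[ 3a^2=2(s^2+st+t^2)\equiv2(s-t)^2\pmod 3. \]
Moreover $A_2^*/A_2\cong\ZZ/3$, and $a\in A_2$ if and only if $s\equiv t\pmod3$. Define
\[ d(x)=3a(x)^2-3x^2. \]
By Theorem \ref{AT}(1) this is a positive definite quadratic form on $N/A_2$. Its values are even and congruent to $0$ or $2$ modulo $3$. For $x\notin A_2$, the number $d(x)$ is the absolute value of the discriminant of $A_2+\ZZ x$. So by Theorem \ref{AT}(2), $W\in\cC_d$ exactly when $d$ is the value of this form at a primitive element of $N/A_2$.

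\begin{lem}\label{local}
Let $v,w\in N$ satisfy $v^2=0$ and $(v,w)=2$, and put $M=\ZZ v+\ZZ w$. \\
(1) There is $x_2\in M$ such that $d(x_2)$ has $2$-adic valuation $1$ or $3$. \\
(2) There is $x_3\in M$ with $d(x_3)\equiv2\pmod3$ or $d(x_3)\equiv6\pmod9$. \\
(3) If a prime $\ell\geq5$ divides $d(x)$ for all $x\in M$, then $\ell\equiv1\pmod3$.
\end{lem}
\begin{proof}
Let $(s,t)$ and $(s',t')$ be the coordinates of $a(v)$ and $a(w)$. Then $d(v)=2(s^2+st+t^2)$ and $d(w+uv)=d(w)+ub+u^2d(v)$, where
\[ b=6(a(v),a(w))-12=2(2ss'+st'+s't+2tt')-12. \]

(1) The $2$-adic valuation of $s^2+st+t^2$ is twice that of $\gcd(s,t)$. If $4\nmid\gcd(s,t)$ we take $x_2=v$. Otherwise $32\mid d(v)$ and $b\equiv4\pmod8$. If $d(w)\equiv2\pmod4$ we take $x_2=w$. If $4\mid d(w)$ we can choose $u$ with $d(w+uv)\equiv8\pmod{16}$.

(2) We may assume that $3$ divides $d(v)$ and $d(w)$, so that $a(v),a(w)\in A_2$. Then $a(v)^2$ is congruent to $0$ or $2$ modulo $3$. In the second case $d(v)=3a(v)^2\equiv6\pmod9$. In the first case $9\mid d(v)$, which forces $3\mid\gcd(s,t)$. Then $3\mid(a(v),a(w))$ and $b\equiv6\pmod9$. So we can choose $u$ with $d(w+uv)\equiv6\pmod9$.

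(3) Suppose that $\ell\equiv2\pmod3$. From $\ell\mid d(v)$ we get $\ell\mid\gcd(s,t)$, hence $b\equiv-12\pmod\ell$. But $b=d(v+w)-d(v)-d(w)$ is divisible by $\ell$, a contradiction.
\end{proof}

\begin{prop}\label{hassett}
There are $v,w\in N$ with $v^2=0$ and $(v,w)=2$ if and only if $W\in\cC_d$ for some $d$ of type I or II.
\end{prop}
\begin{proof}
Suppose that $d(x)=2(s^2+st+t^2)$ with $\gcd(s,t)\in\{1,2\}$. Let $a\in A_2^*$ have coordinates $(s,t)$. Each of $a$ and $a(x)$ lies in $A_2$ exactly when $3\mid d(x)$. Hence $a(x)\equiv\pm a$ modulo $A_2$. After changing the sign of $x$ and adding an element of $A_2$, we may assume that $a(x)=a$. Then $x^2=0$, and $(x,A_2)=\gcd(s,t)\ZZ$ contains $2$. This proves one implication.

Conversely, let $v,w$ be given and take $M,x_2,x_3$ from Lemma \ref{local}. Choose $x_0\in M$ with $x_0\equiv x_2$ modulo $16M$ and $x_0\equiv x_3$ modulo $9M$. Let $k$ and $j$ be the $2$-adic and $3$-adic valuations of $d(x_0)$. Then
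\[ k\in\{1,3\},\qquad j\in\{0,1\},\qquad d(x_0)/3^j\equiv2\pmod3. \]
Put $M'=\ZZ x_0+144M$. For $x=ux_0+144y\in M'$ we have
\begin{equation}\label{cong}
d(x)\equiv u^2d(x_0)\pmod{144}.
\end{equation}
So the greatest common divisor of the values of $d$ on $M'$ is $c=2^k3^je$ with $e$ prime to $6$. By Lemma \ref{local}(3), all prime factors of $e$ are congruent to $1$ modulo $3$.

The image of $M'$ in $N/A_2$ has rank $1$ or $2$, and $d/c$ is a primitive positive definite form on it. In rank $1$ it represents $1$. In rank $2$ it represents infinitely many primes \cite[Theorem 9.12]{Co}. So there is $x=ux_0+144y$ with $d(x)=c\ell$, where $\ell$ is $1$ or a prime at least $5$. Since $9\nmid d(x)$, \eqref{cong} shows that $3\nmid u$, and then that $d(x)/3^j\equiv2\pmod3$. On the other hand $c/3^j=2^ke\equiv2\pmod3$ because $k$ is odd. Hence $\ell\equiv1\pmod3$, and $d(x)$ is of type I or II.

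Finally we replace $x$ by the primitive element of $N/A_2$ of which it is a multiple. This divides $d(x)$ by a square. By the second description in Definition \ref{types}, the result is again of type I or II.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We have $2\leq\gdim\Ku(W)\leq\dim W=4$. By Theorem \ref{main1} and Lemma \ref{order}, the value is $2$ exactly when there are $v,w\in N$ with $v^2=0$ and $(v,w)=1$. By Theorem \ref{AT}(3) this means that $W\in\cC_d$ for some $d$ of type I. By Theorem \ref{main1} and Proposition \ref{hassett}, the value is at most $3$ exactly when $W\in\cC_d$ for some $d$ of type I or II.
\end{proof}

\section{Discussions}

The geometric dimension of a twisted K3 category depends on integral data, as the following examples show.

\begin{cor}
Let $W$ be a very general member of $\cC_d$, where $d=2r^2$ and $r\geq2$. Then $\Ku(W)\cong D^b(S,\alpha)$ for a twisted K3 surface with $r\alpha=0$. Its geometric dimension is $3$ for $r=2$ and $4$ for every $r\geq3$.
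\end{cor}
\begin{proof}
We have $d>6$ and $d\equiv0,2\pmod6$, so $\cC_d$ is nonempty \cite{Ha}. The first part of the proof of Proposition \ref{hassett}, applied with $(s,t)=(r,0)$, gives $v,w$ with $v^2=0$ and $(v,w)=r$. So Lemma \ref{order} gives the equivalence. A very general member of $\cC_d$ lies on no other Hassett divisor, and Theorem \ref{main2} gives the geometric dimension.
\end{proof}

Corollary \ref{vector} cannot be extended to Calabi--Yau components of codimension two, since $N(\Ku(W))=A_2$ for a very general cubic fourfold. It also fails for fractional Calabi--Yau categories. Indeed, the Kuznetsov component of a smooth quartic double solid satisfies $S^2\cong[4]$ (see \cite{Ku5}), and its numerical Euler form is negative definite.

Our results do not decide the rationality of any cubic fourfold, because semiorthogonal decompositions do not have the Jordan--H\"older property (see \cite{Ku4}). They also do not classify all Calabi--Yau components of threefolds. Corollary \ref{vector} applies to every connected component of dimension $2$, but the passage from an isotropic class to a surface uses the moduli spaces behind Theorem \ref{moduli}. We do not know how to construct these for an arbitrary component.

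\begin{question}
Let $\cA$ be a connected Calabi--Yau category of dimension $2$ which is admissible in the derived category of a threefold. Is $\cA$ equivalent to $D^b(S,\alpha)$, where $S$ is a K3 or abelian surface and $2\alpha=0$?
\end{question}

\end{document}
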